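\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dist}{dist}

\title{An Anomalous Weyl Law for the Lyapunov Spectrum\\ of Advection--Diffusion Cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The multiplicative ergodic theorem attaches a Lyapunov spectrum to a compact operator cocycle, but it does not say how large that spectrum is. We answer this question for the transfer operator cocycle of a passive scalar with diffusivity $\kappa$, advected by the two-dimensional stochastic Navier--Stokes equations with power-law forcing. For every $\e\in(0,1]$ and all small $\kappa$, the Lyapunov exponent of index $\lceil\kappa^{\e-1}\rceil$ lies between $-C/\e$ and $-c/\e$, where $c,C>0$ depend on neither $\kappa$ nor $\e$. Thus, for large fixed $\beta$, the number of exponents above $-\beta$ is $\kappa^{-1+\Theta(1/\beta)}$. This count is smaller by a power of $\kappa$ than for the heat equation, and larger by a power of $\kappa$ than for an Anosov map with small noise. The case of index one is the Batchelor scale conjecture for this model. The lower bound rests on a finite-time estimate that converts families of non-colliding pseudo-orbits of the fluid into lower bounds on the growth of $q$-volumes.
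\end{abstract}

\section{Introduction}

Let $(v_t)_{t\in\R}$ be a stationary ergodic process of divergence-free vector fields on $\T^2=\R^2/2\pi\Z^2$. Let $S_{s,t}=S^\kappa_{s,t}$ be the solution operator of
\begin{equation}\label{eq:AD}
\partial_tu+v\cdot\nabla u=\kappa\Delta u.
\end{equation}
For $\kappa>0$ these operators form a cocycle of compact contractions on the space $L^2_0$ of mean-zero functions. It is the transfer operator cocycle of a diffusing particle carried by $v$. Write $\det(S|E)$ for the factor by which an operator $S$ changes volume on a finite-dimensional subspace $E$, and $V_q(S)$ for the supremum of these factors over $\dim E=q$. Kingman's theorem gives constants
\begin{equation}\label{eq:kingman}
l_q=\lim_{t\to\infty}\frac1t\log V_q(S_{0,t})=\lim_{t\to\infty}\frac1t\E\log V_q(S_{0,t})=\inf_{t>0}\frac1t\E\log V_q(S_{0,t}).
\end{equation}
The Lyapunov exponents $0\ge\chi_1\ge\chi_2\ge\cdots\ge-\infty$ are determined by $l_q=\chi_1+\cdots+\chi_q$.

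The multiplicative ergodic theorem (MET) assigns a finite-dimensional equivariant subspace to each finite exponent \cite{Ruelle,GTQ14}. Zaidan \cite{Zaidan} recently made this theorem effective on Banach spaces, controlling these subspaces through finite-time values of $V_q$ and the gaps between exponents. The numbers $l_q$ are the input of that theory, and little is known about them for concrete transfer operator cocycles. It can happen that every nontrivial exponent is $-\infty$ \cite{GTQ21}.

For \eqref{eq:AD}, the exponents are the decay rates of the ``strange eigenmodes'' of chaotic mixing \cite{Pierrehumbert}. Batchelor's theory \cite{Batchelor} suggests that these modes vary on the scale $\sqrt\kappa$, so that $\chi_1$ stays bounded as $\kappa\to0$ \cite{MD}. One would also like to know how many such modes there are. Put
\[
\mathcal N_\kappa(\beta)=\#\{q:\chi_q^\kappa\ge-\beta\}.
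\]
Two classical cases suggest opposite answers. If $v=0$, then $\mathcal N_\kappa(\beta)$ is of order $\beta/\kappa$. For a smooth Anosov map with small noise, the corresponding count stays bounded, because the spectrum converges to the discrete set of Ruelle resonances \cite{GL}.

\subsubsection*{Main Contributions of this Paper}
We show that a randomly forced fluid follows neither pattern. We prove two things:
\begin{enumerate}[label=(\Alph*)]
\item the number of exponents in a fixed bounded interval grows like a positive power of $1/\kappa$, and this power tends to one as the interval grows; and
\item the power is less than one on every bounded interval, with a deficit comparable to the reciprocal of the length of the interval.
\end{enumerate}
Most of the work goes into (A). It requires lower bounds on volumes whose dimension is nearly $1/\kappa$, with a loss per dimension and per unit time that does not depend on $\kappa$.

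\subsection{Statement of Results}

We use the fluid model of Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS}. Let $B(v,w)$ be the Leray projection of $v\cdot\nabla w$, and let $W$ be a cylindrical Wiener process on the mean-zero divergence-free fields.

\begin{assumption}\label{ass}
The velocity is the stationary solution of
\begin{equation}\label{eq:NS}
dv=\big(\nu\Delta v-B(v,v)\big)\,dt+Q\,dW .
\end{equation}
Here $\nu>0$ is fixed, and $Q$ is diagonal in the Fourier basis, with eigenvalues bounded above and below by positive multiples of $|k|^{-\alpha}$ for some $\alpha>5$.
\end{assumption}

Equation \eqref{eq:NS} has a unique stationary measure, and the solution is continuous in $H^4$ \cite[Proposition 1.1]{BBPS}. Assumption \ref{ass} is in force throughout.

\begin{thm}\label{thm:main}
There are constants $0<c<C$, depending only on $\nu$ and $Q$, with the following property. For every $\e\in(0,1]$ there is $\kappa(\e)>0$ such that
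\[
-\frac C\e\ \le\ \chi^\kappa_q\ \le\ -\frac c\e\qquad\text{for }q=\lceil\kappa^{\e-1}\rceil\text{ and }0<\kappa<\kappa(\e).
\]
\end{thm}

\begin{cor}[Weyl law]\label{cor:weyl}
With the same constants, for every $\beta\ge C$ and all sufficiently small $\kappa$,
\[
\kappa^{-1+C/\beta}\le\mathcal N_\kappa(\beta)\le\kappa^{-1+c/(2\beta)} .
\]
\end{cor}

\begin{cor}[Modes at the Batchelor scale]\label{cor:modes}
For $\kappa<\kappa(\e)$, the time-one cocycle has an equivariant finite-dimensional random subspace of dimension at least $\kappa^{\e-1}$ on which, almost surely, every nonzero solution satisfies
\[
\frac c\kappa\le\lim_{t\to\infty}\frac1t\int_0^t\frac{\norm{\nabla u_s}^2}{\norm{u_s}^2}\,ds\le\frac C{\e\kappa}.
\]
\end{cor}

Taking $\e=1$ gives $-C\le\chi_1^\kappa\le-c$. This is the two-dimensional case of the Batchelor scale conjecture as stated in \cite[Conjecture 1]{CC}. Theorem \ref{thm:main} places at least $\kappa^{-1/2}$ exponents in the single interval $[-2C,-c]$. Along any sequence $\kappa\to0$, the spectrum therefore condenses near some finite level, and it cannot converge to a discrete set with finite multiplicities.

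\begin{remark}
The factor $1/\e$ has a heuristic explanation. A space of dimension $q$ can be placed at frequency $\sqrt q$. The flow needs a time of order $\e\log(1/\kappa)$ to carry it to the dissipative frequency $\kappa^{-1/2}$. The noise can then return it, at the cost of a fixed power of $\kappa$ per dimension. The logarithmic cost divided by the time is of order $1/\e$.
\end{remark}

\subsection{Comparison with Previous Work}

\paragraph{On the Size of the Spectrum}
The bound $\chi_1\le-c$ is due to Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS}, and we use their mixing estimates in both halves of the proof. Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY} proved $\chi_1\ge-C_\delta\kappa^{-3-\delta}$ for every $\delta>0$. Punshon-Smith and Rosati \cite{PR} subsequently established unique ergodicity of the projective process. Chemnitz and Chemnitz \cite{CC} obtained a lower bound on $\chi_1$ that is uniform in $\kappa$ for a white-in-time flow with four modes; see also \cite{Stacy} on white-in-time flows. The formal analysis of the covariance equation by Haynes and Vanneste \cite{HV} anticipates a continuous spectrum at zero diffusivity. We know of no earlier theorem showing that the number of Lyapunov exponents in a fixed interval diverges.

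\paragraph{On the Method}
The idea that noise returns scalar mass from high to low frequencies is the \emph{high-frequency stochastic instability} of \cite{HPRY}. The heuristic above is the familiar effect of a small perturbation on a long Jordan block \cite{DH}. Sj\"ostrand \cite{Sj09} bounds the determinant of a randomly perturbed semiclassical operator from below by first placing point perturbations at well-chosen sites, and then using complex analysis to pass to typical perturbations. We follow this plan for a product of many operators. The main new issue is to keep nearly $1/\kappa$ sites apart while the flow moves them. Our upper bound is a phase-space count, in the spirit of fractal Weyl bounds for resonances \cite{Sj90}.

\paragraph{On the Hypotheses}
The polynomial lower bound on the forcing is essential to our proof. We do not treat forcing on finitely many modes or three-dimensional models, and we do not identify the optimal constants in Theorem \ref{thm:main}.

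\subsection{Structure of the Paper}
Section \ref{sec:prelim} collects estimates on volumes and kernels. Section \ref{sec:lower} introduces chains of pseudo-orbits, constructs them, and deduces the lower bound from a finite-time estimate, Theorem \ref{thm:chain}. That estimate is proved in Section \ref{sec:det}. Section \ref{sec:upper} contains the upper bound, and Section \ref{sec:app} the corollaries. Two standard inequalities are recalled in Appendix \ref{app}.

\subsection*{Notations and Conventions}
\begin{enumerate}[label=(\arabic*)]
\item $\norm\cdot$ is the $L^2$ norm or the associated operator norm, and $L=\log(1/\kappa)$.
\item The constants $c,C$ may change from line to line. They depend only on $\nu$ and $Q$. We always take $\kappa$ small, with a threshold that may depend on $\e$.
\item $K_{s,t}(x,y)$ is the kernel of $S_{s,t}$ on $L^2(\T^2)$, and $\Gamma_{s,t}(x,y)$ is the $2\times2$ matrix $(\partial_{x_i}\partial_{y_j}K_{s,t})_{ij}$. The flow of $v$ is $\Phi_{s,t}$.
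\item $a(t)$ is a fixed multiple of $1+\norm{v_t}_{H^4}$, chosen so that $a(t)\ge1+\norm{v_t}_{C^2}$, and $A(s,t)=\int_s^ta$.
\item For $\ell\in\{1,2\}$ we put $\bar\ell=3-\ell$.
\end{enumerate}

\section{Volumes and Kernels}\label{sec:prelim}

We need the following known facts. Item (1) is a standard moment bound \cite[Sections 2.4--2.5]{KS}. Items (2) and (3) are Theorems 1.2 and 1.3 of \cite{BBPS}. In (3) we have integrated their moment bound against the stationary measure.

\begin{prop}\label{prop:known}
There is $\gamma>0$ such that the following hold.
\begin{enumerate}[label=(\arabic*)]
\item $\E\sup_{[0,1]}a^k<\infty$ for every $k$. Hence $\E\sup_{[0,T]}a^k\le C_kT$ for $T\ge1$.
\item There is an a.s.\ finite random variable $D$ such that $\norm{S^0_{0,t}f}_{H^{-1}}\le De^{-\gamma t}\norm f_{H^1}$ for all mean-zero $f$ and all $t\ge0$.
\item For small $\kappa>0$, we have $\norm{S^\kappa_{0,t}}_{L^2_0\to L^2_0}\le D_\kappa\kappa^{-1}e^{-\gamma t}$ for all $t\ge0$, where $\E D_\kappa^2\le C$.
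\end{enumerate}
\end{prop}

\subsection{Volume Growth}
For a finite-dimensional $E\subset H^1\cap L^2_0$ with orthonormal basis $(f_i)$, put $\D(E)=\sum_i\norm{\nabla f_i}^2$. The next lemma combines the trace formula \cite{CF} with the frequency estimate of \cite{Poon}.

\begin{lem}\label{lem:vol}
Let $E_t=S_{0,t}E$. Then $\dim E_t=\dim E$, and for $0\le s\le t$,
\[
-\log\det(S_{0,t}|E)=\kappa\int_0^t\D(E_r)\,dr,\qquad \D(E_t)\le e^{2A(s,t)}\D(E_s).
\]
\end{lem}

\begin{proof}
Work on the maximal interval on which the dimension is preserved. The first identity is the trace formula, since $v\cdot\nabla$ is antisymmetric. Let $P$ be the orthogonal projection onto $E_t$, and evolve an orthonormal basis by $\dot f_i=(1-P)(\kappa\Delta-v\cdot\nabla)f_i$. Then
\[
\frac d{dt}\D(E_t)=-2\kappa\sum_i\norm{(1-P)\Delta f_i}^2+2\sum_i\langle\Delta f_i,v\cdot\nabla f_i\rangle-2\sum_{i,j}\langle\Delta f_i,f_j\rangle\langle f_j,v\cdot\nabla f_i\rangle .
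\]
The last sum pairs a symmetric matrix with an antisymmetric one, so it vanishes. After integration by parts, the middle term is at most $2a\D(E_t)$. This proves the inequality. It also shows that the determinant cannot reach zero in finite time.
\end{proof}

\subsection{Kernel Estimates}

\begin{lem}\label{lem:smooth}
Suppose $a\le\bar a$ on a time interval, and let $0<\tau\le1/\bar a$. For $s,t$ in that interval with $t-s\ge2\tau$, and for $0\le i,j\le2$,
\[
\norm{\nabla^iS_{s,t}f}_\infty\le C(\kappa\tau)^{-(1+i)/2}\norm f,\qquad|\nabla_x^i\nabla_y^jK_{s,t}|\le C(\kappa\tau)^{-(2+i+j)/2}.
\]
On this range, $\Gamma_{s,t}(x,y)$ is $\frac12$-H\"older in its four variables with constant $C(\kappa\tau)^{-3}$. So is $\nabla S_{s,t}f(x)$ in $(t,x)$, when $\norm f\le1$.
\end{lem}

\begin{proof}
For $1\le k\le4$, the usual commutator estimate gives
\[
\tfrac d{dt}\norm{\nabla^ku}^2\le Ca\norm{\nabla^ku}^2-2\kappa\norm{\nabla^{k+1}u}^2.
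\]
Differentiating $\sum_{k=0}^4(\kappa(t-s)/2)^k\norm{\nabla^ku_t}^2$ shows that an evolution of duration $\tau$ maps $L^2$ to $H^4$ with norm at most $C(\kappa\tau)^{-2}$. Agmon's interpolation inequality gives the first bound, which needs only $t-s\ge\tau$. The adjoint evolution is of the same type. Splitting $[s,t]$ at its midpoint and applying Cauchy--Schwarz therefore gives the second bound.

The equation now bounds $\partial_t\nabla_yK$ by $C\bar a(\kappa\tau)^{-5/2}$. Apply $\norm{\nabla F}_\infty^2\le C\norm F_\infty\norm{\nabla^2F}_\infty$ to a time increment $F$ of $\nabla_yK$ to get the H\"older bound in $t$. The bound in $s$ is symmetric, and the bounds in $x$ and $y$ are immediate. The same argument applies to $\nabla S_{s,t}f$.
\end{proof}

To a time interval $[s,t]$ we attach a \emph{diffusion length} and a \emph{distortion}:
\begin{equation}\label{eq:hL}
h=\sqrt{\kappa(t-s)},\qquad\Lambda=\max\Big\{e,\ e^{A(s,t)},\ (t-s)\sup_{[s,t]}a\Big\}.
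\end{equation}
We suppose that $\Lambda h\le1$, and we drop the subscripts $s,t$ for the rest of this section. Taking $\tau=(t-s)/(2\Lambda)$ in Lemma \ref{lem:smooth} gives
\begin{equation}\label{eq:Kder}
|\nabla_x^i\nabla_y^jK|\le\Lambda^Ch^{-2-i-j}\qquad(i,j\le2).
\end{equation}
Fix $y$, and put
\[
J_{r,t}=D\Phi_{r,t}(\Phi_{s,r}y),\qquad J=J_{s,t},\qquad\Sigma=2\kappa\int_s^tJ_{r,t}J_{r,t}^{\mathsf T}\,dr .
\]
We have $\norm{J_{r,t}^{\pm1}}\le\Lambda$, so the eigenvalues of $\Sigma$ lie in $[2h^2\Lambda^{-2},2h^2\Lambda^2]$. Let $G_y(\cdot,y')$ be the Gaussian density with mean $\Phi y+J(y'-y)$ and covariance $\Sigma$, projected to $\T^2$. It also satisfies \eqref{eq:Kder}.

The function $K(\cdot,y')$ is the density at time $t$ of the diffusion $dX=v(X)\,dr+\sqrt{2\kappa}\,d\mathsf b$, started from $X_s=y'$, where $\mathsf b$ is an auxiliary Brownian motion. We keep $v$ fixed in the following estimates.

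\begin{lem}\label{lem:gauss}
\begin{enumerate}[label=(\arabic*)]
\item The probability that $\dist(X_t,\Phi y')\ge\lambda\Lambda h$ is at most $Ce^{-c\lambda^2}$.
\item If $\rho\ge h$ and $|y'-y|\le\rho$, then $\big|\int\varphi(x)(K-G_y)(x,y')\,dx\big|\le C\Lambda^4\rho^2\norm{\nabla\varphi}_\infty$ for every $\varphi\in C^1(\T^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
Gronwall's inequality gives $|X_r-\Phi_{s,r}y'|\le\Lambda\sqrt{2\kappa}\sup|\mathsf b|$ on the universal cover, which proves (1). It also shows that $Z_r=X_r-\Phi_{s,r}y$ has second moment at most $C\Lambda^2\rho^2$. We have
\[
dZ=\big(\nabla v(\Phi_{s,r}y)Z+O(a|Z|^2)\big)\,dr+\sqrt{2\kappa}\,d\mathsf b .
\]
Omitting the quadratic term produces the law $G_y(\cdot,y')$, and changes $Z_t$ by at most $C\Lambda\int_s^ta|Z_r|^2\,dr$. Since $A(s,t)\le\Lambda$, item (2) follows.
\end{proof}

\begin{prop}\label{prop:kernel}
There is a constant $C_*\ge1$ such that the following hold whenever $h\le\Lambda^{-C_*}$.
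\begin{enumerate}[label=(\arabic*)]
\item If $\lambda\ge5$ and $\dist(x,\Phi y)\ge\lambda\Lambda h$, then $|\Gamma(x,y)|\le\Lambda^Ch^{-4}e^{-c\lambda^2}$.
\item If $\dist(x,\Phi y)\le h/\Lambda$, then both singular values of $\Gamma(x,y)$ are at least $1$.
\item If $\vartheta:=(t-s)h^{-1}\sup_{[s,t]}a\le1$ and $x=y+\sqrt2\,h\,e_\ell$, then
\[
h^4\Gamma(x,y)=c_0\,e_{\bar\ell}\otimes e_{\bar\ell}+O(h^{1/6}+\vartheta),\qquad c_0=\frac{e^{-1/2}}{8\pi}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that a function $F$ obeys the bounds \eqref{eq:Kder}, and that
\[
\Big|\int\varphi\,F(\cdot,y')\Big|\le\delta\,(\norm\varphi_\infty+h\norm{\nabla\varphi}_\infty)
\]
whenever $|y'-y|\le h$ and $\varphi$ is supported within distance $h$ of $x$. Mollify $F$ in both variables at scale $\omega h$, where $\omega\le1$. This changes $\nabla_x\nabla_yF(x,y)$ by $O(\Lambda^C\omega h^{-4})$, and the mollified derivative is $O(\delta\omega^{-5}h^{-4})$. Taking $\omega=\min(1,\delta^{1/6})$ gives
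\[
|\nabla_x\nabla_yF(x,y)|\le\Lambda^Ch^{-4}\delta^{1/6}.
\]
With $F=K$ and Lemma \ref{lem:gauss}(1), this proves (1).

Now take $F=K-G_y$ and $\delta=C\Lambda^4h$. In the situations of (2) and (3), put $z=x-\Phi y$, and let $\mathsf g_\Sigma$ be the centred Gaussian density on $\R^2$. Differentiating $G_y$ gives
\[
\Gamma(x,y)=\mathsf g_\Sigma(z)\big(\Sigma^{-1}-\Sigma^{-1}zz^{\mathsf T}\Sigma^{-1}\big)J+O(\Lambda^Ch^{-4+1/6}).
\]
The error absorbs the other terms of the periodization. In (2) we have $z^{\mathsf T}\Sigma^{-1}z\le\frac12$, so the singular values of the main term are at least $c\Lambda^{-5}h^{-4}$. This proves (2) when $C_*$ is large. In (3) we have $\Lambda=e$, $J=I+O(\vartheta)$, $\Sigma=2h^2(I+O(\vartheta))$ and $z=h(\sqrt2e_\ell+O(\vartheta))$. Substitution gives the result.
\end{proof}

\section{Lower Bounds on Volume Growth}\label{sec:lower}

\subsection{Setting and Results}
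Fix a horizon $T\ge1$ and a $p$-dimensional subspace $E\subset H^1\cap L^2_0$. Write $\bar a=\sup_{[0,T]}a$. All sizes are measured against one large parameter $N$, for which we require
\begin{equation}\label{eq:size}
\kappa^{-1},\ p,\ T,\ \bar a,\ \D(E)\ \le\ N.
\end{equation}

\begin{defn}\label{def:chain}
A \emph{chain} for $E$ on $[0,T']$, of length $n\ge1$ and at scale $N$, consists of times $N^{-2}=t_1<\dots<t_{n+1}=T'$ and points $y_{j,b}\in\T^2$, for $1\le j\le n+1$ and $1\le b\le p$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The points $y_{1,b}$ are $N^{-8}$-separated. There are indices $\ell_{1,b}\in\{1,2\}$ and a basis $(u_b)$ of $E$ with $\norm{u_b}\le N$ and
\[
\partial_{\ell_{1,b}}(S_{0,t_1}u_{b'})(y_{1,b})=\delta_{bb'}.
\]
\item Let $h_j,\Lambda_j$ be the quantities \eqref{eq:hL} of the \emph{step} $[t_j,t_{j+1}]$. Then $N^{-9}\le h_j\le\Lambda_j^{-C_*}$, and for $b\ne b'$,
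\[
\dist(y_{j+1,b},\Phi_{t_j,t_{j+1}}y_{j,b})\le h_j/\Lambda_j,\qquad\dist(y_{j+1,b},y_{j+1,b'})\ge\Lambda_jh_j\log N .
\]
\end{enumerate}
\end{defn}

Apart from its initial condition, a chain is a family of $p$ pseudo-orbits that never come close to one another. It may depend on the entire velocity path. The following theorem says that each step of each pseudo-orbit costs at most a fixed power of $N$ in volume, however long the step lasts.

\begin{thm}\label{thm:chain}
There is a constant $C_0$ such that the following holds for small $\kappa$, for $N\ge1/\kappa$ and for $1\le n\le N$. Let $E$ be a random $p$-dimensional subspace determined by the past up to time $0$. Let $\mathcal G$ be an event on which \eqref{eq:size} holds and $E$ has a chain on $[0,T]$, at scale $N$, of length at most $n$. Then
\[
\p\big(\det(S_{0,T}|E)<N^{-C_0pn}\big)\le\p(\mathcal G^c)+2/N.
\]
\end{thm}

We use two constructions of chains. The first always works, but takes many steps. The second takes steps of duration comparable to $\e L$.

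\begin{lem}\label{lem:short}
Assume \eqref{eq:size}, and let $T'\in[1,T]$. Let $Y$ be a $\sqrt\kappa$-separated set of $p$ points. Then $E$ has a chain on $[0,T']$, at scale $N$, that ends at $Y$ and has length at most $CT'\bar a^2\kappa^{-1}\log^2N$.
\end{lem}

\begin{lem}\label{lem:long}
Fix $\e\in(0,1]$, and let $p\le4\kappa^{\e-1}$ and $N=\kappa^{-40}$. There are a horizon $T\in[\kappa^{-2}L,C\kappa^{-2}L]$ and a random variable $\mathfrak n$, depending only on the velocity on $[0,T]$, such that
\[
\E\,\mathfrak n\le\frac{CT}{\e L}
\]
and every $E$ satisfying \eqref{eq:size} has a chain on $[0,T]$, at scale $N$, of length at most $\mathfrak n$.
\end{lem}

We first deduce the lower bound from these three statements.

\subsection{Proof of the Lower Bound in Theorem \ref{thm:main}}
Let $q=\lceil\kappa^{\e-1}\rceil$ and $p=2q$, and take $T$ from Lemma \ref{lem:long}. Let $E_0$ be spanned by the first $p$ eigenfunctions of the Laplacian in $L^2_0$. Put
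\[
E_j=S_{0,jT}E_0,\qquad\D_j=\D(E_j),\qquad X_j=-\log\det(S_{jT,(j+1)T}|E_j).
\]
By stationarity, the preceding results apply to $E_j$ on $[jT,(j+1)T]$. We write $\bar a$ and $\mathfrak n$ for the variables attached to that interval. Proposition \ref{prop:known}(1), with a large moment, gives
\begin{equation}\label{eq:abar}
\E\bar a^4\le\kappa^{-1}.
\end{equation}

\medskip\noindent\textbf{Step one: the expected loss.}
For $n\ge1$ put $N_n=\max(n,\kappa^{-10})^4$ and $M_n=C_0pn\log N_n$. We apply Theorem \ref{thm:chain} at scale $N_n$. Condition \eqref{eq:size} fails with probability at most $(1+\E\D_j^{1/2})N_n^{-1/2}$.

If $n\le\kappa^{-10}$, then Lemma \ref{lem:long} supplies the chain unless $\mathfrak n>n$. If $n>\kappa^{-10}$, then Lemma \ref{lem:short} supplies it unless $\bar a>n^{1/4}$. The latter event has probability at most $n^{-2}=N_n^{-1/2}$, again by Proposition \ref{prop:known}(1). Hence
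\[
\p(X_j>M_n)\le\mathbf 1_{n\le\kappa^{-10}}\,\p(\mathfrak n>n)+C(1+\E\D_j^{1/2})N_n^{-1/2}.
\]
We have $M_{n+1}-M_n\le Cp\log N_n$ and $\sum_nN_n^{-1/2}\log N_n\le C\kappa^{10}L$. Summing over $n$ gives
\begin{equation}\label{eq:rec1}
\E X_j\le CpL(1+\E\,\mathfrak n)+p\kappa^9(1+\E\D_j^{1/2})\le\frac{C_1pT}\e+p\kappa^9(1+\E\D_j^{1/2}),
\end{equation}
with a constant $C_1\ge1$.

\medskip\noindent\textbf{Step two: restarting.}
By Lemma \ref{lem:vol}, the value of $\D$ is at least $e^{-2}\D_{j+1}$ during the last $1/\bar a$ units of time of the interval. Thus $X_j\ge\kappa\D_{j+1}/(e^2\bar a)$, and
\begin{equation}\label{eq:rec2}
\E\D_{j+1}^{1/2}\le e\kappa^{-1/2}(\E\bar a\cdot\E X_j)^{1/2}\le\kappa^{-1}(\E X_j)^{1/2}.
\end{equation}
Initially $\D_0^{1/2}\le Cp\le\kappa^{-4}$. If $\E\D_j^{1/2}\le\kappa^{-4}$, then \eqref{eq:rec1} gives $\E X_j\le2C_1pT/\e\le\kappa^{-4}$, and \eqref{eq:rec2} gives $\E\D_{j+1}^{1/2}\le\kappa^{-4}$. So these bounds hold for every $j$.

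Determinants multiply, so \eqref{eq:kingman} yields $l_{2q}\ge-4C_1q/\e$. The exponents are nonpositive and nonincreasing, so $l_{2q}\le q\chi_q$. Therefore $\chi_q\ge-4C_1/\e$. \qed

\subsection{Proof of Lemma \ref{lem:short}}

\paragraph{The initial configuration}
The functionals $f\mapsto\partial_\ell f(y)$ span the dual of $S_{0,t_1}E$, because its elements have mean zero. Choose $p$ of them whose determinant has maximal modulus. By Cramer's rule, the dual basis $(f_b)$ satisfies $\norm{\partial_\ell f_b}_\infty\le1$ for both values of $\ell$. Hence $\norm{f_b}\le C$.

Lemma \ref{lem:vol} gives $\det(S_{0,t_1}|E)\ge\frac12$. Since $S_{0,t_1}$ is a contraction, the preimages of the $f_b$ in $E$ also have norm at most $C$. Lemma \ref{lem:smooth} then gives $\norm{\nabla^2f_b}_\infty\le CN^{9/2}$.

Move the $p$ evaluation points one at a time, each by at most $N^{-7}$, so that they become $N^{-8}$-separated. This is possible by comparison of areas. The evaluation matrix was the identity, and it changes by $O(N^{-5/2})$ in each entry. Its inverse therefore has norm at most $2$, and the preimages of the new dual basis have norm at most $C\sqrt p\le N$. This gives Definition \ref{def:chain}(i).

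\paragraph{Moving the configuration}
We use displacement interpolation \cite{McCann}. Write $y_b=y_{1,b}$. Label the points $y_b'$ of $Y$, and lift both configurations to $\R^2$, so that $\sum_b|y'_b-y_b|^2$ is minimal. Then $|y'_b-y_b|<5$. Exchanging two labels shows that
\[
\langle y_b-y_{b'}-m,\ y'_b-y'_{b'}-m\rangle\ge0\qquad(b\ne b',\ m\in2\pi\Z^2).
\]
For $0\le s\le1$, the points $(1-s)y_b+sy'_b$ are consequently $\frac12d(s)$-separated on $\T^2$, where $d(s)=\max(N^{-8},s\sqrt\kappa)$.

From the parameter value $s$, take a step with diffusion length
\[
h=\frac{\min\{\kappa/\bar a,\ d(s)\}}{10\log N},
\]
and replace $s$ by $\min(1,s+h/50)$. The step lasts $h^2/\kappa$. The flow moves each point by at most $h/10$, as does the interpolation, and $\Lambda=e$. All conditions in Definition \ref{def:chain}(ii) follow.

Put $h_*=\kappa/(10\bar a\log N)$. At most $C/h_*$ of these steps have $h=h_*$. Each of the others increases $s$ by $d(s)/(500\log N)$, so there are at most $C\kappa^{-1/2}\log^2N$ of them. The total duration is at most $(h_*/\kappa)\sum h\le\frac12$.

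Finally, hold the configuration $Y$ fixed until time $T'$, using equal steps with $h\in[h_*/2,h_*]$. The same conditions hold for these steps, and there are at most $4T'\kappa/h_*^2$ of them. \qed

\subsection{Proof of Lemma \ref{lem:long}}

\paragraph{Proof strategy}
We choose the $p$ pseudo-orbits one after another, treating the earlier ones as moving obstacles. The obstacles occupy little area. Mixing by a diffusion with diffusivity $\kappa^2$ keeps the set of reachable points large.

\paragraph{Preliminary constructions}
Put
\[
\delta=\frac\e{100C_*},\qquad T_0=\max(1,6/\gamma)L,\qquad T=1+T_0\lceil\kappa^{-2}\rceil,\qquad d=\kappa^{1/2-\e/4}.
\]
Divide $[1,T]$ into \emph{epochs} of length $T_0$. Let $\mathcal A$ be the event that $\bar a\le\kappa^{-\delta}/L$ and that, on every epoch, the solution operator with diffusivity $\kappa^2$ has norm at most $\frac1{10}$ on $L^2_0$. Proposition \ref{prop:known}(1),(3) and Markov's inequality give $\p(\mathcal A^c)\le\kappa^4$.

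Work on $\mathcal A$. Divide each epoch $I$ into $\lceil\int_Ia/(\delta L)\rceil$ steps, on which $a$ has equal integrals. These integrals lie between $1$ and $\delta L$. An epoch therefore contains at most $C\kappa^{-\delta}$ steps, and each step satisfies
\[
\Lambda\le\kappa^{-\delta},\qquad\kappa\le h\le\sqrt{\kappa L}\le\Lambda^{-C_*},\qquad\Lambda h\log N\le d .
\]
It suffices to find $p$ sequences of points that are $d$-separated at all step times and satisfy the displacement condition in Definition \ref{def:chain}(ii).

\paragraph{Induction step}
Suppose that fewer than $p$ sequences have been chosen. At each step time, call the closed $d$-balls around their positions \emph{obstacles}. In normalized area $|\cdot|$, their union has measure at most $\kappa^{\e/2}$. Let $U_i$ be the set of points that can be reached at the end of the $i$th epoch by a sequence that starts at time $1$, avoids the obstacles, and satisfies the displacement condition strictly. This set is open. We claim that $|U_i|\ge\frac12$ for all $i$. The claim is clear for $U_0$, the complement of the obstacles at time $1$.

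Assume $|U_i|\ge\frac12$. Start the diffusion with drift $v$ and diffusivity $\kappa^2$ from the uniform distribution on $U_i$, and run it through the next epoch. Its density stays below $2$ by the maximum principle. At any step time it lies in an obstacle with probability at most $2\kappa^{\e/2}$. Its own diffusion length is $\sqrt\kappa\,h$. By Lemma \ref{lem:gauss}(1), it violates the displacement condition on a given step with probability at most $C\exp(-c\kappa^{-1}\Lambda^{-4})$. Summing over the steps, we find that it ends in $U_{i+1}$ with probability at least $\frac9{10}$.

Its initial density is within distance $1$ of the constant $1$ in normalized $L^2$. By the definition of $\mathcal A$, its final density is within $\frac1{10}$ of that constant. Thus $|U_{i+1}|\ge\frac8{10}$. This proves the claim, and a further sequence exists.

\paragraph{Counting the steps}
The $p$ starting points are $\sqrt\kappa$-separated. Lemma \ref{lem:short} joins $E$ to them during $[0,1]$. On $\mathcal A^c$ we use Lemma \ref{lem:short} on all of $[0,T]$, with any $\sqrt\kappa$-separated target. We may therefore take
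\[
\mathfrak n=C\bar a^2\kappa^{-1}L^2(1+T\mathbf 1_{\mathcal A^c})+\lceil\kappa^{-2}\rceil+\frac{A(0,T)}{\delta L}.
\]
By \eqref{eq:abar} and Cauchy--Schwarz, the first term has expectation at most $C\kappa^{-3/2}L^2(1+T\kappa^2)$, which is at most $T/L$. The other two terms have expectation at most $CT/(\e L)$. \qed

\section{From Chains to Determinants}\label{sec:det}

This section proves Theorem \ref{thm:chain}.

\paragraph{Proof strategy}
We embed the velocity in a holomorphic family $v+w^\xi$ with polynomially many parameters. For small real $\xi$, the perturbed path has nearly the same law as $v$. A chain singles out one Taylor coefficient, of order $2pn$, of a $p\times p$ minor of the perturbed solution operator. We show that this coefficient is at least one. The Remez inequality then bounds the minor from below for most $\xi$.

\subsection{Preliminary Constructions}
Put
\[
\eta=N^{-1000},\qquad r=2\pi/\lceil\eta^{-6}\rceil,\qquad R=r^{-13},\qquad\rho_0=r^{10}.
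\]
Rescale a fixed smooth nonnegative bump to obtain a function of integral one supported in $[0,r]\times\{|x|\le r\}$. Let $(\psi_\iota)_{\iota\in\mathcal I}$ be those of its translates by the grid $r\Z^3$ whose time support lies in $[0,T]$. We call these functions \emph{kicks}. The family is deterministic, and $|\mathcal I|\le N^C$. For $\xi\in\mathbb C^{\mathcal I}$, with $|\xi|=\max_\iota|\xi_\iota|$, put $g^\xi=\sum_\iota\xi_\iota\nabla^\perp\psi_\iota$, where $\nabla^\perp=(-\partial_2,\partial_1)$. Then
\[
\norm{g_t^\xi}_{H^3}+\norm{\partial_tg_t^\xi}_{H^3}\le r^{-9}|\xi| .
\]

We prescribe the low modes of the perturbation and let the equation determine its high modes, as in the theory of determining modes \cite{FP}. Let $\Pi$ be the projection onto the frequencies $|k|\le R$. Write $\mathcal B(w)=B(v,w)+B(w,v)+B(w,w)$, and consider the equation
\begin{equation}\label{eq:w}
w_t=\Pi g_t^\xi-\int_0^te^{\nu(t-s)\Delta}(1-\Pi)\mathcal B(w)_s\,ds .
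\end{equation}

\begin{lem}\label{lem:family}
As long as $a\le N$, equation \eqref{eq:w} has a unique solution $w^\xi$ in the unit ball of $C_tH^2$, for each $|\xi|\le\rho_0$. It is adapted, holomorphic in $\xi$, and real for real $\xi$. Moreover, the following hold.
\begin{enumerate}[label=(\arabic*)]
\item $\norm{w_t^\xi}_{H^2}\le2r^{-9}|\xi|$ and $\norm{w_t^\xi-g_t^\xi}_{H^2}\le CNr^4|\xi|$.
\item If $g^\xi=g^{\xi'}$ on $[s,t]$, then $\norm{w^\xi_t-w^{\xi'}_t}_{H^2}\le2e^{-\nu R^2(t-s)/4}\norm{w^\xi_s-w^{\xi'}_s}_{H^2}$.
\item For real $\xi$, the path $v+w^\xi$ solves \eqref{eq:NS} with $W$ replaced by $W+\int f^\xi\,dt$, where $f^\xi$ is adapted and $\norm{f_t^\xi}\le N^C|\xi|$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $\mathcal B$ is Lipschitz from the unit ball of $H^2$ to $H^1$, with constant $CN$. Also,
\[
\norm{e^{\nu t\Delta}(1-\Pi)}_{H^1\to H^2}\le Ct^{-1/2}e^{-\nu R^2t/2}.
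\]
The integral in \eqref{eq:w} therefore has Lipschitz constant at most $CN/R\le\frac12$. This remains true in the supremum norm weighted by $e^{\nu R^2t/4}$. The contraction principle gives the solution and its dependence on $\xi$. It gives (1) because $\norm{(1-\Pi)g}_{H^2}\le R^{-1}\norm g_{H^3}$, and the weighted estimate started at time $s$ gives (2). For (3), take
\[
f^\xi=Q^{-1}\Pi\big(\partial_tg^\xi-\nu\Delta g^\xi+\mathcal B(w^\xi)\big),
\]
and use $\norm{Q^{-1}\Pi}\le CR^\alpha$.
\end{proof}

For a complex divergence-free perturbation $w$, let $S[w]$ be the solution operator on $[0,T]$ with velocity $v+w$. It depends holomorphically on $w\in L^\infty_{t,x}$. The energy inequality $\frac d{dt}\norm u^2\le\norm w_\infty^2\norm u^2/(2\kappa)$ shows that $\norm{S[w]}\le2$ when $\norm w_\infty\le1/N$.

\subsection{A Large Taylor Coefficient}
Fix a velocity path satisfying \eqref{eq:size}, and a chain of length $n\le N$ on $[0,T]$. By Proposition \ref{prop:kernel}(2), we can choose indices $\ell_{j+1,b}$ successively so that the entries
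\[
d_{j+1,b}:=\Gamma_{t_j,t_{j+1}}(y_{j+1,b},y_{j,b})_{\ell_{j+1,b},\,\ell_{j,b}}
\]
have modulus at least $\frac12$. Put $d_{1,b}=1$. Let $\zeta$ be a smooth probability density, obtained by rescaling a fixed bump, with support in $\{|x|\le r\}$. Define
\[
\varphi_b=-\partial_{\ell_{n+1,b}}\zeta(\cdot-y_{n+1,b}),\qquad F[w]=\det\big(\langle\varphi_b,S[w]u_{b'}\rangle\big)_{b,b'},\qquad F(\xi)=F[w^\xi].
\]
Since $\norm{\varphi_b}\le r^{-3}$ and $\norm{u_b}\le N$, Hadamard's inequality gives
\begin{equation}\label{eq:Fup}
|F[w]|\le N^{Cp}\quad\text{if }\norm w_\infty\le1/N,\qquad|F(\xi)|\le N^{Cp}\det(S[w^\xi]|E)\quad\text{for real }\xi.
\end{equation}

\begin{lem}\label{lem:coef}
Let $M=2pn$. There are distinct $\iota_1,\dots,\iota_M\in\mathcal I$ such that $|\partial_{\xi_{\iota_1}}\cdots\partial_{\xi_{\iota_M}}F(0)|\ge1$.
\end{lem}

\begin{proof}
\textbf{Step one: choosing the kicks.}
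A single incompressible point kick acts with rank two. We use pairs of kicks, placed so that Proposition \ref{prop:kernel}(3) reduces the rank to one. Let $\tau=\eta^2/\kappa$. For $j\le n$ and $b\le p$, choose a \emph{first} and a \emph{second} kick, supported within $O(r)$ of the respective space-time points
\[
\big(t_j+(2b-2)\tau,\ y_{j,b}\big),\qquad\big(t_j+(2b-1)\tau,\ y_{j,b}+\sqrt2\,\eta\,e_{\ell_{j,b}}\big).
\]
We call this pair the \emph{node} $(j,b)$, and $j$ its \emph{layer}. A layer lasts at most $3N^2\eta^2$, while every step of the chain lasts at least $N^{-18}$. Enumerate the chosen kicks in time order as $\psi_1,\dots,\psi_M$. Let $I_k$ be the interval of length $2r$ whose first half is the time support of $\psi_k$. These intervals are at least $\tau/2$ apart. Write $w(z)$ for $w^\xi$ when $\xi$ has coordinates $z\in\mathbb C^M$ at the chosen kicks and vanishes elsewhere.

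\medskip\noindent\textbf{Step two: separating the kicks.}
Let $w_k(z_k)$ be the solution produced by the $k$th kick alone, and put $\tilde w(z)=\sum_k\mathbf 1_{I_k}w_k(z_k)$. By Lemma \ref{lem:family}(2), the field $w(z)$ has norm at most $2e^{-\nu R^2r/4}$ between the intervals $I_k$. Applying the same item on each $I_k$ gives
\[
\sup_t\norm{w(z)-\tilde w(z)}_{H^2}\le4e^{-\nu R^2r/4}\qquad(|z|\le\rho_0).
\]
Both fields have supremum norm at most $1/(2N)$. By \eqref{eq:Fup} and Cauchy's estimates, the coefficients of $z_1\cdots z_M$ in $F[w(z)]$ and in $F[\tilde w(z)]$ differ by at most $N^{CM}e^{-\nu R^2r/4}\le1$. It suffices to show that the second coefficient has modulus at least $2$.

By Lemma \ref{lem:family}(1), the derivative of $\mathbf 1_{I_k}w_k$ at zero equals $\nabla^\perp(\psi_k+\theta_k)$, where $\theta_k$ is supported in $I_k\times\T^2$ and $\norm{\theta_k}_\infty\le CNr^4$. In particular,
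\begin{equation}\label{eq:theta}
\norm{\theta_k}_{L^1}\le\eta^{16}.
\end{equation}

\medskip\noindent\textbf{Step three: a determinant formula.}
Let $u$ solve \eqref{eq:AD}, and let $\varphi$ solve the adjoint equation. Adding $z\nabla^\perp\psi$ to the velocity changes their pairing, to first order, by
\[
z\iint\psi\,(\partial_1\varphi\,\partial_2u-\partial_2\varphi\,\partial_1u)=z\sum_{\ell=1}^2(-1)^\ell\iint\psi\,\partial_{\bar\ell}\varphi\,\partial_\ell u .
\]
Enlarge each $I_k$ by $\tau/8$ on both sides. The first variation of the solution operator over the enlarged interval is then an integral of bounded rank-one operators, indexed by $(s_k,x_k,\ell_k)$. The coefficient of $z_1\cdots z_M$ in $F[\tilde w(z)]$ depends only on these $M$ first variations, and is multilinear in them.

Suppose for a moment that each of the $M$ operators varies by $z_k$ times one such rank-one operator. With $Z=\operatorname{diag}(z_k)$, the matrix defining $F$ becomes $\mathsf D+\mathsf CZ(1-\mathsf GZ)^{-1}\mathsf B$. Here
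\begin{align*}
\mathsf G_{kk'}&=\mathbf 1_{k'<k}\,\Gamma_{s_{k'},s_k}(x_k,x_{k'})_{\ell_k,\bar\ell_{k'}},&\mathsf B_{kb}&=\partial_{\ell_k}(S_{0,s_k}u_b)(x_k),\\
\mathsf C_{bk}&=\langle\varphi_b,\partial_{y_{\bar\ell_k}}K_{s_k,T}(\cdot,x_k)\rangle,&\mathsf D_{bb'}&=\langle\varphi_b,S_{0,T}u_{b'}\rangle .
\end{align*}
Since $\det(1-\mathsf GZ)=1$, the Schur complement formula shows that its determinant is
\[
\det\begin{pmatrix}1-\mathsf GZ&\mathsf B\\-\mathsf CZ&\mathsf D\end{pmatrix}.
\]
The coefficient of $z_1\cdots z_M$ in this expression is $(-1)^M\det\mathfrak M$, where $\mathfrak M=\left(\begin{smallmatrix}\mathsf G&\mathsf B\\\mathsf C&\mathsf D\end{smallmatrix}\right)$. By multilinearity, the coefficient we want is, up to sign,
\begin{equation}\label{eq:expansion}
\sum_{\ell\in\{1,2\}^M}\int\det\mathfrak M\ \prod_{k=1}^M(-1)^{\ell_k}(\psi_k+\theta_k)(s_k,x_k)\,ds_k\,dx_k .
\end{equation}

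\medskip\noindent\textbf{Step four: normalizing the matrix.}
Each kick supplies one row and one column of $\mathfrak M$. The row of a first kick and the column of a second kick are called \emph{outer}. The other row and column of a node are called \emph{inner}. We regard the column of $u_b$ as the outer column $(0,b)$, and the row of $\varphi_b$ as the outer row $(n+1,b)$. The entries of the latter are averages of $\partial_{\ell_{n+1,b}}$-derivatives over the $r$-ball around $y_{n+1,b}$.

Reorder the columns so that the diagonal pairs the outer row $(j,b)$ with the outer column $(j-1,b)$, and pairs the inner row and column of each node. Then perform the following operations.
\begin{itemize}
\item Multiply every entry whose column is in layer $i$ and whose row is in layer $j$ by $\eta^{2(j-i-1)}$.
\item Multiply every inner row and every inner column by $\eta^3$.
\item Divide the outer row $(j,b)$ by $d_{j,b}$, and every inner row by $c_0$.
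\end{itemize}
Call the result $\mathfrak M'$. The three operations scale rows and columns, and
\begin{equation}\label{eq:scale}
\det\mathfrak M=\pm(c_0\eta^{-4})^{pn}\prod_{j,b}d_{j,b}\cdot\det\mathfrak M'.
\end{equation}

Expand the product in \eqref{eq:expansion}. In a given term, call the node $(j,b)$ \emph{regular} if both of its kicks carry $\psi$ rather than $\theta$, its first kick has index $\ell_{j,b}$, and its second kick has index $\bar\ell_{j,b}$. Call it \emph{defective} otherwise. The initial columns and terminal rows count as regular. Put $\sigma=\eta^{1/7}\le N^{-142}$.

By Lemma \ref{lem:smooth}, with $N^{-18}/4$ in place of its parameter $\tau$, the entries of $\mathfrak M$ between different layers are bounded by $N^{60}$ and are $\frac12$-H\"older with that constant. For entries of $\mathfrak M'$ involving no factor $\theta$, we obtain the following estimates.
\begin{enumerate}[label=(\alph*)]
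\item An entry is $O(\sigma)$ if its layers differ by at least two. The same holds if they differ by one and the entry lies in an inner row or column. In both cases it has gained a factor $\eta^2$ or smaller.
\item The entry in outer row $(j,b)$ and outer column $(j-1,b')$ is $O(N^{60})$. If $(j,b)$ and $(j-1,b)$ are regular, it equals $\delta_{bb'}+O(\sigma)$. Indeed, moving the kicks to the times and points of the chain causes an error $O(N^{60}\eta^{1/2})$. For $j=1$ we then use Definition \ref{def:chain}(i). For $j>1$ we use the definition of $d_{j,b}$ when $b=b'$, and Proposition \ref{prop:kernel}(1) with $\lambda=\log N-1$ when $b\ne b'$.
\item An entry between different nodes of one layer is $O(\sigma)$. These nodes are at least $\frac12N^{-9}$ apart, while the relevant diffusion length and flow displacement are $O(N\eta)$. So Proposition \ref{prop:kernel}(1) applies with $\lambda=N$.
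\item The inner diagonal entry of a node is $\eta^4/c_0$ times an entry of $\Gamma$. It is $1+O(\sigma)$ if the node is regular, and $O(\sigma)$ otherwise. This follows from Proposition \ref{prop:kernel}(3), with $h=\eta$ and $\vartheta\le N^2\eta$. By Lemma \ref{lem:smooth}, variation over the supports of the kicks contributes $O(\eta^{-2}r^{1/2})=O(\eta)$.
\end{enumerate}
All other entries vanish by time ordering.

If a kick carries $\theta_k$, its position is arbitrary, but Lemma \ref{lem:smooth} still bounds its row and column in $\mathfrak M'$ by $O(\eta^{-6})$. Multiply that row and that column by $\eta^8$, so that their entries are $O(\sigma)$. In exchange, multiply $\theta_k$ by $\eta^{-16}$. By \eqref{eq:theta}, its $L^1$ norm is still at most one.

\medskip\noindent\textbf{Step five: summing the terms.}
The matrix has size at most $3N^2$. In the unique term in which all nodes are regular, $\det\mathfrak M'=1+O(N^4\sigma)$ throughout the domain of integration. The kicks are probability densities. After we remove the prefactor in \eqref{eq:scale}, this term therefore contributes $\pm(1+O(N^4\sigma))$.

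Consider a term with $k\ge1$ defective nodes. The inner row of each defective node has Euclidean norm $O(N\sigma)$. At most $2k$ outer rows are exempt from the second assertion in (b), and they have norm $O(N^{61})$. Every other row has norm at most $1+O(N\sigma)$. Hadamard's inequality bounds the term by $2(CN^{123}\sigma)^k$. There are at most $N^2$ nodes, and a node can be defective in $15$ ways. The sum of all such terms is thus at most
\[
2\big((1+CN^{123}\sigma)^{N^2}-1\big)\le CN^{125}\sigma .
\]
Since $|d_{j,b}|\ge\frac12$, the modulus of \eqref{eq:expansion} is at least $\frac12(c_0\eta^{-4}/2)^{pn}\ge2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:chain}}
Let $\rho_1=N^{-k_1}$, where $k_1$ is a large constant depending only on $\nu$ and $Q$. We choose it so that
\[
\frac{\rho_1}{\rho_0}\le\frac1{4|\mathcal I|N^2},\qquad\int_0^T\norm{f_t^\xi}^2\,dt\le N^{-2}\quad\text{for }|\xi|\le\rho_1 .
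\]
Here $f^\xi$ is set to zero from the first time at which $a$ exceeds $N$. Let $\mathcal U$ be the real cube $[-\rho_1,\rho_1]^{\mathcal I}$, with its uniform probability measure.

Fix a sample point in $\mathcal G$ and a chain as in the theorem. Let $F$ and $M\le2pn$ be as in Lemma \ref{lem:coef}. Let $P$ be the Taylor polynomial of $F$ of degree $n_*=k_2M$, where $k_2$ is another large integer constant. By \eqref{eq:Fup} and Cauchy's estimate on complex lines through the origin,
\[
\sup_{\mathcal U}|F-P|\le N^{Cp}(4|\mathcal I|N^2)^{-n_*}.
\]
A real polynomial $f$ of degree at most $n_*$ satisfies Bernstein's inequality $|f'(0)|\le(n_*/\rho_1)\sup_{[-\rho_1,\rho_1]}|f|$. Apply it in each of the $M$ variables of Lemma \ref{lem:coef}. This gives
\[
\sup_{\mathcal U}|P|\ge(\rho_1/n_*)^M\ge N^{-(k_1+3)M}.
\]
By Lemma \ref{lem:remez}, outside a subset of $\mathcal U$ of measure at most $1/N$ we have
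\[
|F|\ge(4|\mathcal I|N)^{-n_*}\Big(\tfrac12N^{-(k_1+3)M}-N^{Cp-k_2M}\Big)\ge N^{-CM},
\]
provided $k_2$ is large enough. Together with \eqref{eq:Fup}, this shows that, for a suitable constant $C_0$,
\begin{equation}\label{eq:mostxi}
\text{on }\mathcal G,\text{ the set }\big\{\xi\in\mathcal U:\det(S[w^\xi]|E)<N^{-C_0pn}\big\}\text{ has measure at most }1/N.
\end{equation}
This statement no longer refers to the chain, so no measurable choice of chain is needed.

For fixed $\xi\in\mathcal U$, let $v^\xi$ be the solution of \eqref{eq:NS} with initial value $v_0$ and noise $W+\int f^\xi\,dt$. By Lemma \ref{lem:girsanov}, the laws of $(E,v^\xi)$ and $(E,v)$ differ by at most $1/N$ in total variation. On $\mathcal G$, Lemma \ref{lem:family}(3) and pathwise uniqueness give $v^\xi=v+w^\xi$. Consequently
\[
\p\big(\det(S_{0,T}|E)<N^{-C_0pn}\big)\le\frac1N+\p(\mathcal G^c)+\p\big(\mathcal G\cap\{\det(S[w^\xi]|E)<N^{-C_0pn}\}\big).
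\]
Average over $\xi\in\mathcal U$, and apply Fubini's theorem and \eqref{eq:mostxi}. \qed

\section{Upper Bounds on Volume Growth}\label{sec:upper}

We now prove $\chi_q\le-c/\e$ for $q=\lceil\kappa^{\e-1}\rceil$. Proposition \ref{prop:known}(3) gives $\chi_1\le-\gamma$. It therefore suffices to treat $\e\le\e_0$, where $\e_0\le\frac1{20}$ is a small constant. We first observe that exponential mixing forces every trajectory to stretch.

\begin{lem}\label{lem:stretch}
Let $T\ge1$ and $y\in\T^2$, and put $\mathcal K=\max_{0\le t\le T}\norm{D\Phi_{0,t}(y)}$. Then $\mathcal K^6A(0,T)^2\ge ce^{\gamma T}/D$, with $D$ as in Proposition \ref{prop:known}(2).
\end{lem}

\begin{proof}
The matrices $D\Phi_{0,t}(y)$ have determinant one, so their inverses also have norm at most $\mathcal K$. For $Z_t=\Phi_{0,t}(y+z)-\Phi_{0,t}y$, variation of constants gives
\[
|Z_t|\le\mathcal K|z|+\mathcal K^2\int_0^ta|Z_s|^2\,ds.
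\]
If $|z|\le\rho:=1/(8\mathcal K^3A(0,T))$, a continuity argument gives $|Z_t|\le2\mathcal K\rho\le\frac14$ on $[0,T]$.

Let $f$ be a smooth probability density supported in the $\rho$-ball around $y$, minus its mean, with $\norm f_{H^1}\le C\rho^{-2}$. Let $\varphi$ equal one on the unit ball around $\Phi_{0,T}y$, and have mean at most $\frac12$ and $H^1$ norm at most $C$. Then
\[
\tfrac12\le\langle S^0_{0,T}f,\varphi\rangle\le CDe^{-\gamma T}\rho^{-2},
\]
which is the assertion.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}]
Take $T=14\e L/\gamma$. For small $\kappa$, the event
\[
A(0,T)\le CT,\qquad\bar a:=\sup_{[0,T]}a\le T,\qquad D\le T
\]
has probability at least $\frac12$, by Proposition \ref{prop:known} and Markov's inequality. We work on this event. The interval $[0,T]$ has $h=\sqrt{\kappa T}$ and $\Lambda\le\kappa^{-C\e}$. Choose $\e_0$ so that each of the finitely many powers $\Lambda^C$ below is at most $\kappa^{-1/100}$.

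\medskip\noindent\textbf{Step one: linearization.}
Partition $\T^2$ into squares of side $\rho\in[\kappa^{2/5},2\kappa^{2/5}]$. For $y'$ in the square with centre $y$, put $\widetilde K(x,y')=G_y(x,y')$. Apply Lemma \ref{lem:gauss}(2) with $\varphi=(K-\widetilde K)(\cdot,y')$, and use \eqref{eq:Kder}. This gives
\begin{equation}\label{eq:HS}
\iint|K-\widetilde K|^2\le\Lambda^C\rho^2h^{-3}\le\kappa^{-3/4}.
\end{equation}

\medskip\noindent\textbf{Step two: rank.}
Fix a square with centre $y$, and write $J_t=D\Phi_{0,t}(y)$. As a function of $y'$, the kernel $G_y(x,y')$ is a sum of translates of the Gaussian density with covariance
\[
\Sigma_0=J_T^{-1}\Sigma J_T^{-\mathsf T}=2\kappa\int_0^TJ_t^{-1}J_t^{-\mathsf T}\,dt .
\]
The translates are centred at $y+J_T^{-1}(x+m-\Phi_{0,T}y)$, for $m\in2\pi\Z^2$. Their standard deviations are at most $2\Lambda h\le\kappa^{1/20}\rho$.

For each $x$, at most one centre lies in the concentric square of side $2\rho$. On the original square, the other translates contribute $O(e^{-L^2})$ in total. Up to an error of the same size, we may replace the remaining translate by its periodization with period $3\rho$. The Fourier coefficients of that periodization have modulus $(3\rho)^{-2}\exp(-k^{\mathsf T}\Sigma_0k/2)$, for $k\in\frac{2\pi}{3\rho}\Z^2$.

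Keep only the frequencies with $k^{\mathsf T}\Sigma_0k\le L^2$. This causes a uniform error of at most $\kappa^{-C}e^{-L^2/4}$. Both semiaxes of this ellipse exceed the lattice spacing. It therefore contains at most $C\rho^2L^2/\sqrt{\det\Sigma_0}$ lattice points.

Integrating over $[0,1/\bar a]$ shows that the smaller eigenvalue of $\Sigma_0$ is at least $c\kappa/\bar a$. Integrating the trace over an interval of length $1/\bar a$ on which $\norm{J_t}$ attains its maximum shows that the larger eigenvalue is at least $c\kappa\mathcal K^2/\bar a$. By Lemma \ref{lem:stretch},
\[
\sqrt{\det\Sigma_0}\ge c\kappa\mathcal K/\bar a\ge\kappa e^{\gamma T/7}=\kappa^{1-2\e}.
\]
Summing over the squares and using \eqref{eq:HS}, we obtain an operator of rank at most $CL^2\kappa^{2\e-1}\le q/4$. Its distance from $S_{0,T}$ in squared Hilbert--Schmidt norm is at most $2\kappa^{-3/4}$.

\medskip\noindent\textbf{Step three: volumes.}
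Every singular value of $S_{0,T}$ with index greater than $q/2$ is consequently at most
\[
\big(8\kappa^{-3/4}/q\big)^{1/2}\le3\kappa^{1/10}.
\]
The same holds for its restriction to $L^2_0$. All singular values are at most one, and $V_q$ is the product of the first $q$. Thus $V_q(S_{0,T})\le(3\kappa^{1/10})^{q/2}$ with probability at least $\frac12$, and $V_q(S_{0,T})\le1$ always. By \eqref{eq:kingman},
\[
\chi_q\le\frac{l_q}q\le\frac{\log(3\kappa^{1/10})}{4T}\le-\frac{\gamma}{700\,\e}.\qedhere
\]
\end{proof}

\section{Applications}\label{sec:app}

\begin{proof}[Proof of Corollary \ref{cor:weyl}]
With $\e=C/\beta$, Theorem \ref{thm:main} gives $\chi_q\ge-\beta$ for $q=\lceil\kappa^{\e-1}\rceil$. Hence $\mathcal N_\kappa(\beta)\ge\kappa^{\e-1}$. With $\e=c/(2\beta)$, it gives $\chi_q<-\beta$ at the corresponding index. Hence $\mathcal N_\kappa(\beta)\le q-1<\kappa^{\e-1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:modes}]
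The time-one operators form a strongly measurable cocycle of compact contractions of a separable Hilbert space, over an invertible base. The semi-invertible MET \cite{GTQ14,Zaidan} assigns to each finite exponent an equivariant subspace whose dimension is its multiplicity. Every nonzero vector in a finite sum of these subspaces has an exponential growth rate equal to one of the corresponding exponents.

Take the sum of the subspaces belonging to $\chi_1,\dots,\chi_q$, where $q=\lceil\kappa^{\e-1}\rceil$. By Theorem \ref{thm:main}, these exponents lie in $[-C/\e,-c]$. The norm of a solution is monotone, so growth rates along integer times and real times agree. The identity
\[
\log\frac{\norm{u_t}}{\norm{u_0}}=-\kappa\int_0^t\frac{\norm{\nabla u_s}^2}{\norm{u_s}^2}\,ds
\]
completes the proof.
\end{proof}

\appendix
\section{Two Standard Inequalities}\label{app}

\begin{lem}[Brudnyi--Ganzburg \cite{BG}]\label{lem:remez}
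Let $\mathcal U\subset\R^d$ be a convex body, and let $\mathcal V\subset\mathcal U$ have positive measure. Every real polynomial $P$ of degree at most $n$ satisfies
\[
\sup_{\mathcal U}|P|\le\big(4d\,|\mathcal U|/|\mathcal V|\big)^n\sup_{\mathcal V}|P| .
\]
In particular, if $P\ne0$, the set where $|P|\le\frac12(4dN)^{-n}\sup_{\mathcal U}|P|$ has relative measure at most $1/N$.
\end{lem}

\begin{lem}\label{lem:girsanov}
Let $W$ be a cylindrical Wiener process for a filtration $(\mathcal F_t)$, and let $Y$ be $\mathcal F_0$-measurable. Suppose that $f$ is progressively measurable and $\int_0^T\norm{f_t}^2dt\le\delta^2$ a.s. Then the laws of $(Y,W)$ and $(Y,W+\int f\,dt)$ on $[0,T]$ differ by at most $\delta/2$ in total variation.
\end{lem}

\begin{proof}
By Girsanov's theorem, there is a measure under which the second pair has the law that the first has under $\p$. The relative entropy of $\p$ with respect to this measure is at most $\delta^2/2$. Apply Pinsker's inequality.
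\end{proof}

\end{document}
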